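# The fibers of the commutator map on finite simple groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a finite simple group and let $N(g)$ be the number of solutions of $[x,y]=g$. Garion and Shalev proved that $N(g)=(1+o(1))|G|$ for almost all $g$. We estimate $N(g)$ for every $g\ne1$. For groups of Lie type over $\mathbb F_q$ we show that $N(g)=|G|(1+O(q^{-c\,\mathrm{supp}(g)}))$, with absolute constants, unless $g$ is a transvection in a linear or unitary group. For these transvections we find the correct main term. In $A_n$ we have $N(g)\sim|G|$ exactly when $g$ fixes $o(n)$ points. As an application, the commutator map of a simply connected simple algebraic group is flat away from the center.

## 1. Introduction

### 1.1 Groups of Lie type

For an element $g$ of a finite group $G$, let $N(g)$ be the number of pairs $(x,y)\in G\times G$ with $[x,y]=g$. Write $\omega_\chi=\chi/\chi(1)$. By a formula of Frobenius,
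$$\nu(g)=\nu_G(g):=\frac{N(g)}{|G|}=\sum_{\chi\in\mathrm{Irr}(G)}\omega_\chi(g).\tag{1}$$
The main theorem of Garion and Shalev [GS] says that, for simple $G$, we have $\nu(g)=1+o(1)$ outside a set of size $o(|G|)$. Which elements really have to be excluded?

The explicit good sets in [GS] consist of regular semisimple elements in bounded rank, and of elements with small centralizer in large rank. Larsen, Shalev and Tiep [LST] extended the theorem to products of disjoint words, again for almost all elements.

Less is known about an arbitrary $g$. The Ore conjecture, proved in [LOST], says that $\nu(g)>0$. Larsen and Lu [LL] showed that $\nu(g)=O_n(1)$ for non-central $g\in SL_n(q)$. The character bounds of Larsen and Tiep [LT] suffice for elements of large support. Shalev [Sh] conjectured that in bounded rank $\nu(g)\to1$ for all $g\neq1$. This is known to fail for transvections in $PSL_3(q)$ and $PSU_3(q)$, an observation which we believe is due to Singla and Tiep.

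If $G$ is classical, the *support* $\mathrm{supp}(g)$ is the codimension of the largest eigenspace of a lift of $g$ on the natural module over $\overline{\mathbb F}_q$. For exceptional groups put $\mathrm{supp}(g)=1$. We write $PSL_n^\epsilon$ for $PSL_n$ if $\epsilon=1$ and for $PSU_n$ if $\epsilon=-1$. In the next two results, $c>0$ and the implied constants are absolute.

**Theorem 1.1.** *Let $G$ be a finite simple group of Lie type over $\mathbb F_q$ and let $1\ne g\in G$. If $G=PSL_n^\epsilon(q)$ with $n\ge3$, assume that $g$ is not a transvection. Then*
$$N(g)=|G|\bigl(1+O(q^{-c\,\mathrm{supp}(g)})\bigr).$$

**Theorem 1.2.** *Let $g$ be a transvection in $PSL_n^\epsilon(q)$, $n\ge3$, and let $d=\gcd(n,q-\epsilon)$.*

*(i) If $\epsilon=1$ then $\nu(g)=\bigl(1+\frac{n-2}{d}\bigr)(1+O(q^{-c}))$.*

*(ii) If $\epsilon=-1$ and $n$ is odd then $\nu(g)=1-\frac1d+O(q^{-c})$.*

*(iii) If $\epsilon=-1$ and $n$ is even then $\nu(g)=1+O(q^{-c})$.*

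Thus (i) and (ii) are the only counterexamples to Shalev's conjecture. Away from them the conjecture holds as $q\to\infty$, in every characteristic and with no bound on the rank.

When $q$ and $\mathrm{supp}(g)$ are both bounded, Theorem 1.1 gives only $\nu(g)=O(1)$, and we do not compute the limit. Equidistribution can fail in this range, and the error term is optimal apart from the value of $c$:

**Proposition 1.3.** *Fix $q$ and $\ell\ge2$. Let $g_n\in PSL_n(q)$ be the image of $1+A$, where $A^2=0$ and $A$ has rank $\ell$. Then $\liminf_{n}\nu(g_n)\ge1+q^{-\ell}$.*

### 1.2 Alternating groups

Permutations with at most $n^{1-\varepsilon}$ fixed points are treated in [GS]. We cover all permutations.

**Theorem 1.4.** *Let $g\in A_n$ have $\alpha n$ fixed points. The following hold uniformly as $n\to\infty$.*

*(i) If $g$ moves at least $n^{19/20}$ points then $\nu(g)=(1+o(1))\prod_{i\ge1}(1-\alpha^i)^{-1}$.*

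*(ii) Otherwise $\nu(g)\to\infty$.*

In particular every fiber has size at least $(1-o(1))|A_n|$, and $\nu(g)\to1$ if and only if $\alpha\to0$.

### 1.3 Algebraic groups

**Corollary 1.5.** *Let $\mathbf G$ be a simply connected simple algebraic group over an algebraically closed field. Its commutator map is flat over $\mathbf G\setminus Z(\mathbf G)$. The fibers over this set are irreducible, except that the fiber over a transvection of $SL_n$, $n\geq 3$, has $n-1$ components.*

Flatness for $SL_n$ is the main result of [LL]. Lie algebra analogues of the fibers over transvections were studied by Gan and Ginzburg [GG] and by Losev [Lo].

### 1.4 Notation and layout

We write $a\ll b$ for $a=O(b)$. The positive constant $c$ may decrease from line to line. Bold letters denote algebraic groups in characteristic $p$, and the corresponding plain letters denote their fixed points under a Steinberg map $F$. The number of classes of $G$ is $k(G)$, and $p(m)=e^{O(\sqrt m)}$ is the partition function. For a subgroup $U$ put
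$$\rho_\chi(U)=|U|^{-1}\sum_{u\in U}\omega_\chi(u).$$
This is the relative dimension of the space of $U$-fixed vectors, so it lies in $[0,1]$.

Sections 2 and 3 contain the tools. Sections 4 and 5 treat bounded and large rank, leaving out the elements of support one. These require cancellation in (1), which is found in Section 6. Section 7 completes the proofs for groups of Lie type, and Section 8 deals with $A_n$.

## 2. Character theoretic tools

We refer to [Ca, GM] for Deligne–Lusztig theory. A quasisimple group of Lie type of rank $r$ has $O(q^r)$ classes [FG], and its non-trivial characters have degree at least $q^{cr}$ [LaSe].

**Theorem 2.1** (Larsen–Tiep [LT]). *If $g$ is a non-central element of such a group, then $|\omega_\chi(g)|\le\chi(1)^{-c\,\mathrm{supp}(g)/r}$ for all irreducible $\chi$.*

Suppose that $G\lhd H$, that $H/G$ is abelian, and that each $\chi\in\mathrm{Irr}(H)$ restricts to a sum of $t_\chi$ distinct irreducible characters. This holds for cyclic quotients and for regular embeddings [Lu1]. By Clifford theory, exactly $t_\chi$ characters of $H/G$ fix $\chi$ under multiplication, and on $G$ we have
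$$\sum_{\psi\in\mathrm{Irr}(G)}\omega_\psi=\frac1{|H:G|}\sum_{\chi\in\mathrm{Irr}(H)}t_\chi^2\,\omega_\chi.\tag{2}$$

In the rest of this section $\mathbf H$ is connected reductive and $F$ is a Frobenius map.

**Theorem 2.2.** *Let $\mathbf L$ be an $F$-stable Levi subgroup, and let $q$ be large in terms of the rank.*

*(i) Lusztig induction $R_L^H$ satisfies the Mackey formula.*

*(ii) The two-variable Green function $Q_L^H(u,v)$ vanishes unless $v\in\overline{u^{\mathbf H}}$.*

Part (i) is proved in [BM] and part (ii) in [DM]. The latter uses Lusztig's comparison of $R_L^H$ with induction of sheaves, which needs no assumption on $p$; see [Lu2, Introduction].

Let $\chi$ lie in the Lusztig series of a semisimple element $s$ of the dual group $H^*$, and put $\mathbf C=C_{\mathbf H^*}(s)^\circ$. Jordan decomposition [Lu1] is a bijection from this series to the irreducible characters of $C_{H^*}(s)$ lying over unipotent characters of $C$. It preserves multiplicities in Deligne–Lusztig characters up to a common sign. Let $\eta$ be a unipotent character of $C$ below the image of $\chi$. Then
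$$\chi(1)\ge|H^*:C_{H^*}(s)|_{p'}\,\eta(1).\tag{3}$$
For an $F$-stable maximal torus $\mathbf T$ of $\mathbf C$, let $\omega_{\mathbf T,s}$ be the Deligne–Lusztig character $R_{\mathbf T}(s)$ of $H$ divided by its degree. Set
$$\mu_\eta(\mathbf T)=\frac{|T|\,\langle\eta,R_T^C1\rangle\,\deg R_T^C1}{|C|\,\eta(1)}.$$
This is a signed measure of total mass 1. It is a product measure when $\mathbf C$ is a direct product. A class function is *uniform* if it is a combination of Deligne–Lusztig characters.

**Lemma 2.3.** *If $f$ is uniform then $\langle\omega_\chi,f\rangle=\sum_{\mathbf T}\mu_\eta(\mathbf T)\langle\omega_{\mathbf T,s},f\rangle$.*

*Proof.* By the orthogonality relations, the uniform projection of $\chi$ is proportional to $\sum_{\mathbf T}|T|\langle\eta,R_T^C1\rangle R_{\mathbf T}(s)$. The ratio $\deg R_{\mathbf T}(s)/\deg R_T^C1$ does not depend on $\mathbf T$. So the projection of $\omega_\chi$ is proportional to $\sum\mu_\eta(\mathbf T)\omega_{\mathbf T,s}$. Both take the value 1 at the identity, since the regular character is uniform. ∎

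**Lemma 2.4.** *Let $\mathbf P=\mathbf L\mathbf U$ be an $F$-stable parabolic subgroup. Then*
$$\rho_\chi(U)=\frac1{|H:P|}\sum_{\mathbf P^*\ni s}\rho_\eta\bigl(R_u(\mathbf P^*)\cap C\bigr),$$
*where $\mathbf P^*$ runs over the $F$-stable parabolic subgroups of $\mathbf H^*$ of the dual type.*

*Proof.* The average of a class function over $U$ is its product with the uniform function $R_L^H(\mathrm{reg}_L)$. By the Mackey formula for a torus, the average of $\omega_{\mathbf T,s}$ over $U$ is $|H:P|^{-1}$ times the number of $\mathbf P^*$ containing $\mathbf T$. Lemma 2.3 therefore gives
$$\rho_\chi(U)=|H:P|^{-1}\sum_{\mathbf P^*\ni s}\mu_\eta\{\mathbf T:\mathbf T\subseteq\mathbf P^*\cap\mathbf C\}.$$
The same computation in $\mathbf C$ shows that $\mu_\eta\{\mathbf T\subseteq\mathbf Q\}=\rho_\eta(R_u(\mathbf Q)^F)$ for every $F$-stable parabolic subgroup $\mathbf Q$ of $\mathbf C$. ∎

## 3. Classical groups: counting characters

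Here and in Sections 5 and 6, $H$ is one of $GL_n^\epsilon(q)$ (type A), $Sp_{2n}(q)$, $SO_{2n+1}(q)$ with $q$ odd, or $SO^\pm_{2n}(q)$, where $SO$ refers to the connected algebraic group. Let $G$ be the corresponding group $SL^\epsilon$, $Sp$ or $\Omega$. Then $t_\chi\le n$ in type A, and $t_\chi\le2$ otherwise.

In type A let $Y$ be the one-dimensional torus with $q-\epsilon$ rational points, and call these points *special*. Otherwise let $Y$ be the affine line with coordinate $\lambda+\lambda^{-1}$, and call $\pm2$ special. The eigenvalues of $s\in H^*$ define an effective divisor $\sum m_y\,y$ of degree $n$ on $Y$, and $C=\prod_yC_y$. For special $y$ the factor $C_y$ is again a group in our list, with parameter $m_y$. The other factors are $GL^\pm_{m_y}(q^{\deg y})$.

The *label* of $\chi$ is the family $(m_y,\eta_y)_y$, where $\eta=\bigotimes\eta_y$. There are $p(m_y)$ choices for $\eta_y$ in a factor of type A, and $e^{O(\sqrt{m_y})}$ in any factor. Each label belongs to $O(1)$ characters. For $GL_n^\epsilon$, $SO_{2n+1}$ and $Sp_{2n}$ the labelling is bijective, provided that for $Sp_{2n}(q)$ with $q$ odd we read $\eta_{-2}$ as a unipotent character of one of the groups $O^\pm_{2m_{-2}}(q)$.

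**Lemma 3.1.** *Suppose that $a_y(0)=1$ and $|a_y(m)|\le e^{O(\sqrt m)}$, and that $a_y(1)=\sigma(y)$ for all but at most two closed points $y$, where $|\sigma|\le1$. Put*
$$\sum_jK_jz^j=\prod_y\sum_ma_y(m)z^{m\deg y},\qquad L(\sigma,z)=\prod_y(1-\sigma(y)z^{\deg y})^{-1}.$$

*(i) If $\sigma=1$ then $K_j=q^j(\gamma+O(q^{-0.4(j+1)}))$, where $\gamma=1+O(q^{-0.4})$ is independent of $j$.*

*(ii) If $L(\sigma,z)$ is $1$ or $1-z$ then $K_j\ll q^{0.6j}$.*

*Proof.* Divide the first product by the second, and let $|z|\le q^{-0.6}$. At most two local factors of the quotient are merely $O(1)$, and the rest are $1+O(|z|^{2\deg y})$. There are $O(q^d)$ points of degree $d$, so the quotient is holomorphic and $O(1)$ on this disc. Cauchy's estimate gives (ii).

In (i), $L(1,z)$ is $(1-\epsilon z)/(1-qz)$ or $1/(1-qz)$. Hence $K_j=q^j\sum_{i\le j}b_iq^{-i}$ with $b_0=1$ and $b_i\ll q^{0.6i}$. ∎

In particular, a part of degree $j$ of a label can be chosen in $O(q^j)$ ways.

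**Lemma 3.2.** *Let $k\ge1$.*

*(i) $H$ has at most $e^{O(\sqrt k)}$ unipotent characters of degree at most $q^{kn}$. If $G$ is quasisimple then $\sum_{\eta\ne1}\max_{u\ne1}|\omega_\eta(u)|\ll q^{-c}$, where $\eta$ and $u$ are unipotent.*

*(ii) $G$ has at most $q^{O(k)}$ irreducible characters of degree at most $q^{kn}$.*

*(iii) All but $O(nq^{n-0.4n^{1/3}})$ irreducible characters of $G$ have degree at least $|G|_p\,q^{-O(n^{2/3})}$.*

*Proof.* The standard centralizer formulae show that the classes below, if of support $\ell$, have dimension at least $n(\ell-O(1))$.

(i) Let $A$ be the degree of $\eta(1)$ as a polynomial in $q$. The formulae of [Ca, 13.8] express $\eta(1)$ as a product of $O(n)$ terms, each at least a constant times its leading power of $q$. Hence $\eta(1)\ge q^{A-O(n)}$. Now $2A$ is the dimension of a special unipotent class in the complex group of the same type, and this class determines the family of $\eta$. If $\eta(1)\le q^{kn}$, the class has support $\ell=O(k)$. There are at most $2p(\ell)$ classes of support $\ell$. Each has $O(\sqrt k)$ distinct Jordan block sizes, so its family has $e^{O(\sqrt k)}$ members.

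By Theorem 2.1 the sum in (i) is therefore at most $\sum_{k\ge1}e^{O(\sqrt k)}q^{-ck}\ll q^{-c}$.

(ii) Since $t_\chi\le q+1$, it suffices to treat $H$. By (3), $\chi(1)\ge q^{\frac12\dim s^{\mathbf H^*}-O(n)}$, so $s$ has support $\ell=O(k)$. If $\ell\ge n/2$, use $k(H)\ll q^n$. Otherwise some special point has $m_y\ge n-\ell$. There are at most $q+1$ choices for $y$, then $e^{O(\sqrt k)}$ for $\eta_y$, and $q^{O(k)}$ for the rest of the label.

(iii) Let $a$ be the degree of the part of the label carried by the points with $m_y\ge2$ and, outside type A, by $\pm2$. Lemma 3.1, with $\sigma=0$ for this part, shows that $O(q^{n-0.4a})$ characters of $H$ have a given $a$. If $a\le n^{1/3}$, then $C$ is the product of a group of order $q^{O(n^{2/3})}$ and a torus of order at most
$$q^n\prod_{\deg y\le n}(1+q^{-\deg y})\ll q^nn^{O(1)}.$$
Apply (3). Restriction to $G$ changes numbers and degrees by a factor $O(n)$. ∎

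## 4. Groups of bounded rank

Let $\mathbf G$ be simple and simply connected of rank $r$. Call a non-central element *minimal* if it has an eigenspace of codimension one on some non-trivial irreducible module $M$. By the classification of irreducible groups containing pseudoreflections (see [GuS, §§7–8]), the image of $\mathbf G$ is then $SL(M)$, $Sp(M)$, or $SO(M)$ with $p$ and $\dim M$ odd.

**Lemma 4.1.** *Let $g\in\mathbf G$ be neither central nor minimal. Let $\mathbf L$ be a Levi subgroup with $\dim Z(\mathbf L)=k\ge1$, and let $h\in\mathbf L\cap\overline{g^{\mathbf G}}$. Then $\dim g^{\mathbf G}-\dim h^{\mathbf L}\ge2k+2$.*

*Proof.* Conjugacy classes in reductive groups have even dimension. Suppose first that $h\notin Z(\mathbf G)$. It suffices to show that $\dim h^{\mathbf G}-\dim h^{\mathbf L}\ge2k$, with equality only if $h$ is minimal.

The torus $\mathbf S=Z(\mathbf L)^\circ$ acts on $E=\mathrm{Lie}\,\mathbf G/\mathrm{Lie}\,C_{\mathbf G}(h)$, the centralizer being reduced. Centralizers of tori are smooth, so for each subtorus $\mathbf S'$,
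$$\dim E^{\mathbf S'}=\dim h^{C_{\mathbf G}(\mathbf S')}.$$
Group the non-zero weights of $\mathbf S$ on $E$ by the rational lines they span. By this formula each line has even total multiplicity. Moreover the lines span $X(\mathbf S)\otimes\mathbb Q$. Otherwise a non-trivial subtorus would centralize a dense subset of $h^{\mathbf G}$, and hence $\mathbf G$. This proves the inequality.

In case of equality there are exactly $k$ lines, each of multiplicity 2. Take a non-trivial subtorus on which $k-1$ of them vanish, and a maximal proper Levi subgroup $\mathbf M$ containing its centralizer. Let $\mathbf P^\pm=\mathbf M\mathbf U^\pm$ be the opposite parabolic subgroups. Then
$$\sum_\pm\bigl(\dim\mathbf U^\pm-\dim C_{\mathbf U^\pm}(h)\bigr)=\dim h^{\mathbf G}-\dim h^{\mathbf M}\le2.$$
Both terms are positive, since $\mathbf U^\pm$ is an open cell of $\mathbf G/\mathbf P^\mp$, on which $h$ acts non-trivially. So $h$ fixes a prime divisor $D$ of $\mathbf G/\mathbf P^+$ pointwise.

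Let $\mathcal L$ be the ample generator of $\mathrm{Pic}(\mathbf G/\mathbf P^+)\cong\mathbb Z$. Then $h$ acts on $\mathcal L|_D$ by a scalar $\lambda$, so $h-\lambda$ maps $H^0(\mathcal L)$ into $H^0(\mathcal L(-D))$. The latter space has dimension at most one. Restricting to the socle of $H^0(\mathcal L)$, we see that $h$ is minimal.

Now let $h$ be central. Then $h^{-1}g$ is unipotent, so $\overline{g^{\mathbf G}}$ contains $hx$ for some root element $x$. Here $r\ge2$, as $g$ is not minimal. Apply the first case to $hx$ in a Levi subgroup of semisimple rank one. This gives $\dim g^{\mathbf G}\ge2r+2\ge2k+2$. ∎

We now bound characters by inducing from Levi subgroups, in the spirit of [BLST, TT, LL].

**Proposition 4.2.** *If $g\in G=\mathbf G^F$ is neither central nor minimal, then $\nu_G(g)=1+O_r(q^{-c})$.*

*Proof.* Constants may depend on $r$, and we may assume $q$ is large. Choose a regular embedding $\mathbf G\subseteq\mathbf H$ of bounded dimension and use (2), where $t_\chi\ll1$.

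For $\chi$ in the series of $s$, let $\mathbf L$ be dual to the centralizer of $Z(\mathbf C)^\circ$, and put $k=\dim Z(\mathbf L)-\dim Z(\mathbf H)$. Then $\chi=\pm R_L^H\psi$ for some $\psi\in\mathrm{Irr}(L)$. There are $O(1)$ classes of centralizers $\mathbf C$, and $s\in Z(\mathbf C)$. So $O(q^k|H:G|)$ characters have a given $k$. By Theorem 2.1, those with $k=0$ contribute $1+O(q^{-c})$.

Suppose $F$ is a Frobenius map. It remains to prove
$$|\omega_\chi(g)|\ll q^{-k-1}\qquad(k\ge1).\tag{4}$$
Write $\chi(g)=\pm\sum_h\psi(h)R_L^H(1_h)(g)$, where $h$ runs over class representatives of $L$ and $1_h$ is the indicator function of $h^L$. By the character formula for $R_L^H$ and Theorem 2.2(ii), only elements $h\in\overline{g^{\mathbf G}}$ contribute. These form $O(1)$ classes.

The Mackey formula and induction on the dimension show that $R_L^H$ has operator norm $O(1)$. Hence $|R_L^H(1_h)(g)|^2\ll|C_H(g)|/|C_L(h)|$. Since $\chi(1)=\psi(1)|H:L|_{p'}$, we obtain
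$$|\omega_\chi(g)|\ll\max_h\,q^{-(\dim g^{\mathbf G}-\dim h^{\mathbf L})/2}.$$
Now (4) follows from Lemma 4.1.

For Suzuki and Ree groups take $\mathbf H=\mathbf G$ and put $Q=\sqrt q$. A given $\mathbf L$ accounts for $O(Q^k)$ characters, of degree $\gg Q^{(\dim\mathbf G-\dim\mathbf L)/2}$. By Cauchy–Schwarz and $\sum_\chi|\chi(g)|^2=|C_G(g)|$, they contribute $O(Q^{(k+\dim\mathbf L-\dim g^{\mathbf G})/2})$. In types $B_2,G_2,F_4$, proper $F$-stable Levi subgroups have $k+\dim\mathbf L\le4,4,14$ respectively. Non-trivial $F$-stable classes have dimension at least $6,6,16$. The result follows. ∎

## 5. Classical groups of large rank

We return to the notation of Section 3, with $n$ large. Let $U_1$ be the unipotent radical of the stabilizer of a singular point. For $GL_n(q)$ we use instead an incident point–hyperplane pair, and write $U',U''\le U_1$ for the radicals belonging to the point and to the hyperplane.

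**Lemma 5.1.** *We have $\sum_{1\ne\chi\in\mathrm{Irr}(G)}\rho_\chi(U_1)\ll q^{-c}$. For $SL_n(q)$, the corresponding sums for $U'$ and $U''$ are at most $e^{O(\sqrt n)}$.*

*Proof.* We first sum Lemma 2.4 over $\mathrm{Irr}(H)$. The subgroups $\mathbf P^*\ni s$ correspond to singular points, or pairs, fixed by $s$. Say that such a point *belongs to* a special $y$ if it lies in the eigenspace of $y$. For a pair we require the eigenvalue $y$ both on the point and on the quotient by the hyperplane.

Consider first the objects belonging to no special point. Their eigenvalues determine one or two points of $Y$ of degree at most 2, which carry a part of the label of some degree $b$. These objects form a proportion at most $q^{b-2n+O(1)}$ of all objects, and there are at most $q^{n-b+O(\sqrt n)}$ such labels. Their total contribution is at most $q^{-n+O(\sqrt n)}$.

Now fix a special $y$ and put $j=n-m_y$. The objects belonging to $y$ form a proportion $O(q^{-2j})$. The relevant unipotent radical in $C_y$ has order at least $q^{m_y-1}$. By Lemma 3.2(i), the sum of its $\rho_{\eta_y}$ over all $\eta_y$ is $O(1)$, and for $j=0$ the sum over $\eta_y\ne1$ is $O(q^{-c})$. The rest of the label has $O(q^j)$ choices, so the terms with $j\ge1$ contribute $O(1/q)$.

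If $j=0$ and $s$ is central, then $\eta_y=1$ gives a linear character. If $j=0$ and $s$ is not central, then $H=Sp_{2n}(q)$, $q$ is odd and $y=-2$; here the proportion is $O(1/q)$.

So the non-linear characters of $H$ contribute $O(q^{-c}|H:G|)$. By (2), this proves the first claim outside type A. In type A, if $t_\chi>1$ then the label is invariant under a non-trivial translation of $Y$. There are $O(nq^{n/2})$ such labels. They have all $m_y\le n/2$, so $\rho_\chi(U_1)\le n^2q^{-n+O(1)}$. Their contribution is negligible even with the weight $t_\chi^2\le n^2$.

For $U'$ and $U''$ the proportion is at most $q^{-j}$, so each $y$ contributes $O(\sum_{m\le n}p(m))$. The second claim follows from (2). ∎

The next lemma combines Gluck's method of restricting to a unipotent subgroup [Gl] with the rank of Gurevich and Howe [GH].

**Lemma 5.2.** *Let $g\in G$ satisfy $2\le\mathrm{supp}(g)\le\ell_0$, and let $\chi\in\mathrm{Irr}(G)$. With constants depending on $\ell_0$,*
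$$|\omega_\chi(g)|\le\rho_\chi(U_1)+q^{-n+O(1)},$$
*except that for $SL_n(q)$ the term $q^{-n/2+O(1)}(\rho_\chi(U')+\rho_\chi(U''))$ must be added.*

*Proof.* We start with an observation going back to Howe [Ho]. Let $Z$ be a central subgroup of $U$ with $U/Z$ abelian. Suppose $g$ normalizes $U$ and centralizes $Z$. Let $Z$ act on a $\langle g\rangle U$-module $M_\beta$ by a character $\beta$, and let $A_\beta$ be the quotient of $U/Z$ by the radical of $(a,b)\mapsto\beta([a,b])$. Then
$$|\mathrm{tr}(g\,|\,M_\beta)|\le|A_\beta:C_{A_\beta}(g)|^{-1/2}\dim M_\beta.\tag{5}$$
Indeed, on a $g$-stable $U$-isotypic component $M_1\otimes M_2$, with $M_1$ irreducible, $g$ acts as a tensor product $g_1\otimes g_2$ of unitary operators. Representatives of $A_\beta$ form a basis of $\mathrm{End}(M_1)$, which $g_1$ permutes up to scalars. Thus $|\mathrm{tr}\,g_1|^2\le|C_{A_\beta}(g)|$, while $(\dim M_1)^2=|A_\beta|$.

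**Case 1.** $G\ne SL_n(q)$. Write the natural module as $(X\oplus X')\perp V_0$, where $X,X'$ are totally singular, $g$ is scalar on $X\oplus X'$, and $\dim V_0=O(1)$. Then $|X|=q^{n-O(1)}$. Let $U$ be the unipotent radical of the stabilizer of $X$, and $Z$ its subgroup acting trivially on $X^\perp$. For $w,w'\in X$, the group $Z$ contains
$$z(w,w'):v\mapsto v+(v,w)w'\pm(v,w')w,$$
with the plus sign in the symplectic case. Put $Z_w=z(w,X)$ and $R_\beta=\{w:\beta(Z_w)=1\}$, a subspace of $X$.

We have $U/Z\cong X\otimes V_0$. The commutator of $w\otimes a$ and $w'\otimes a'$ is $z(w,(a,a')w')$, up to sign and field conjugation. Hence $A_\beta\cong(X/R_\beta)\otimes V_0$, and the index in (5) is $|X:R_\beta|^{\mathrm{supp}(g)}\geq|X:R_\beta|^2$. Decomposing the module of $\chi$ under $Z$, we get
$$|\omega_\chi(g)|\le\sum_\beta\frac{\dim M_\beta}{\chi(1)}\,\frac{|R_\beta|}{|X|}=\frac1{|X|}\sum_{w\in X}\rho_\chi(Z_w).$$

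For $w\ne0$ let $U_1$ belong to $\langle w\rangle$. Then $[U_1,U_1]\le Z_w\le U_1$ and $|Z_w|=q^{n-O(1)}$. Every non-trivial linear character of $U_1$ has at least $|U_1|q^{-O(1)}$ conjugates under the Levi factor. This follows from Witt's lemma; for $Sp_{2n}(q)$ with $q$ even there are further orbits, with stabilizers $O^\pm_{2n-2}(q)$ in $Sp_{2n-2}(q)$, and these are large enough too. So each such character has multiplicity at most $\chi(1)q^{O(1)}/|U_1|$ in $\chi$. Therefore $\rho_\chi(Z_w)\le\rho_\chi(U_1)+q^{O(1)}/|Z_w|$, as required.

**Case 2.** $G=SL_n(q)$. Take a $g$-stable decomposition $X\oplus V_0\oplus X'$, with $\dim X=\dim X'=n/2-O(1)$ and $g$ scalar on $X\oplus X'$. Let $U$ belong to the flag $X\subset X\oplus V_0$, and let $Z=X\otimes X'^*$. If $\beta$, viewed as a bilinear form, has rank $k$, then the index in (5) is $q^{2k\,\mathrm{supp}(g)}\ge q^{4k}$. For random $w\in X$ and $f\in X'^*$, the probability that $\beta$ is trivial on $Z_{w,f}=w\otimes X'^*+X\otimes f$ is $q^{-2k}$. Hence $|\omega_\chi(g)|$ is at most the average of $\rho_\chi(Z_{w,f})$.

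For $w,f\ne0$ let $U_1$ belong to $(\langle w\rangle,\ker f)$. Then $[U_1,U_1]\le Z_{w,f}\le U_1$. Linear characters non-trivial on both $U'$ and $U''$ contribute at most $q^{-n+O(1)}$, as before. Those trivial on exactly one of them form two orbits, and in each a proportion $q^{-n/2+O(1)}$ is trivial on $Z_{w,f}$. This gives the stated bound for $\rho_\chi(Z_{w,f})$.

Finally, $f=0$ has probability $q^{-n/2+O(1)}$, and the same argument gives $\rho_\chi(Z_{w,0})\le\rho_\chi(U')+q^{-n/2+O(1)}$ for $w\ne0$. The case $w=0\neq f$ is symmetric, and $w=f=0$ has probability $q^{-n+O(1)}$. ∎

**Proposition 5.3.** *There is an absolute $n_0$ such that, if $n\ge n_0$ and $\mathrm{supp}(g)\ge2$, then*
$$\sum_{1\ne\chi\in\mathrm{Irr}(G)}|\omega_\chi(g)|\ll q^{-c\,\mathrm{supp}(g)}.$$

*Proof.* By Theorem 2.1 and Lemma 3.2(ii), the sum is at most $\sum_{k\ge1}q^{O(k)-ck\,\mathrm{supp}(g)}$. This suffices when $\mathrm{supp}(g)$ exceeds an absolute constant $\ell_0$.

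Let $\mathrm{supp}(g)\le\ell_0$, and let $\lambda$ be the dominant eigenvalue of $g$. Counting the $G$-images of $\mathrm{im}(g-\lambda)$, together with $\ker(g-\lambda)$ for $SL_n$, gives $|g^G|\ge q^{4n-O(1)}$. By Cauchy–Schwarz, the characters of large degree in Lemma 3.2(iii) contribute at most
$$\bigl(k(G)|C_G(g)|\bigr)^{1/2}\,|G|_p^{-1}\,q^{O(n^{2/3})}\le q^{-n+O(n^{2/3})}.$$
By Lemmas 5.1 and 5.2, the other non-trivial characters contribute at most
$$O(q^{-c})+q^{-n/2+O(\sqrt n)}+nq^{-0.4n^{1/3}+O(1)}.$$
For large $n$ the total is $O(q^{-c})$. ∎

## 6. Elements of support one

In this section both $n$ and $q$ are unrestricted. We evaluate (1) using Lemma 2.3.

**Proposition 6.1.** *Let $g\in SL_n^\epsilon(q)$, $n\ge3$, have support one. If $g$ is a transvection then*
$$\nu(g)=(1+O(q^{-c}))\sum_{j=0}^{n-2}\epsilon^j+O(q^{-c}).$$
*Otherwise $\nu(g)=1+O(q^{-c})$.*

*Proof.* Put $x=\epsilon q$ and $[n]=(x^n-1)/(x-1)$. Up to conjugacy in $H$, $g=\zeta g_a$ with $\zeta\in Z(H)$ and $a\zeta^n=1$. Here $g_a=\mathrm{diag}(a,1,\dots,1)$ for $a\ne1$, and $g_1$ is a transvection. Identify the special points of $Y$ with the characters of $Z(H)$.

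For a maximal torus $\mathbf T$ of $\mathbf C$ of type $(w_y)$, $w_y\in S_{m_y}$, put
$$\phi=[n]^{-1}\sum_{y\text{ special}}y(a)\,\mathrm{fix}(w_y).$$
Then
$$\omega_{\mathbf T,s}(g_a)=\phi\quad(a\ne1),\qquad\omega_{\mathbf T,s}(g_1)=\frac{x^{n-1}\phi-1}{x^{n-1}-1}.\tag{6}$$
The first equality is the Deligne–Lusztig character formula. The second is Morris's formula for Green polynomials at a transvection (see [LL, §3]), combined with Ennola duality. All class functions on $H$ are uniform. So (6) also holds for $\omega_\chi$, with $\phi$ replaced by its $\mu_\eta$-mean $\phi_\chi$.

If $\eta_y$ corresponds to a partition $\lambda$, the mean of $\mathrm{fix}(w_y)$ is $p_1(\partial s_\lambda/\partial p_1)/s_\lambda$, evaluated at the power sums $p_i=1/(1-x^i)$. This equals
$$f(\lambda)=\sum_{(i,j)\in\lambda}x^{j-i}.$$
To see this, differentiate at $z=0$ the hook-content formula for $s_\lambda$ at $p_i=(1-z^i)/(1-x^i)$ [Ma, I.3, Example 3]. (For $\epsilon=a=1$, compare Hildebrand [Hi].)

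Let $f_m=\sum_{\lambda\vdash m}f(\lambda)$. At most $p(j)$ partitions have first row $m-j$, with equality for $j\le m/2$. Boxes outside the first row have content at most $m/2-2$. Hence $\sum_{\lambda\vdash m}|f(\lambda)|\ll q^{m-1}$, and
$$f_m=x^{m-1}(\beta+O(q^{-0.4m})),\qquad\beta=\frac x{x-1}\sum_{j\ge0}p(j)x^{-j}=1+O(1/q).$$

We have $\omega_\chi(\zeta)=\prod_y\sigma(y)^{m_y}$, where $\sigma(y)$ is the value at $\zeta$ of the norm of $y$. If $\zeta\ne1$ then $L(\sigma,z)=1$, because the divisors of each positive degree have equidistributed norms. Let $K_j$ be as in Lemma 3.1, with local coefficients $p(m)\sigma^m$ and with the factor at one special point $y$ omitted. Then
$$\Sigma:=\frac1{q-\epsilon}\sum_\chi\omega_\chi(\zeta)\phi_\chi$$
is the average over special $y$ of $[n]^{-1}\sum_{j=0}^{n-1}y(\zeta)^{-j}f_{n-j}K_j$.

If $\zeta\ne1$, Lemma 3.1(ii) gives $\Sigma=1+O(q^{-0.4})$. If $\zeta=1$, Lemma 3.1(i) gives
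$$\Sigma=\frac{\beta\gamma x^{n-1}}{[n]}\sum_{j=0}^{n-1}\epsilon^j+O(q^{-0.4}),$$
since the errors form geometric series in $j$ and in $n-j$.

When $a=1$, formula (6) tells us to multiply $\Sigma$ by $x^{n-1}/(x^{n-1}-1)$ and to subtract $\sum_\chi\omega_\chi(\zeta)/((q-\epsilon)(x^{n-1}-1))$. By Lemma 3.1 the subtracted term is $\epsilon^{n-1}+O(q^{-0.4})$ if $\zeta=1$, and $O(q^{-0.4})$ otherwise. This gives the claimed values, apart from the weights in (2).

A character with $t_\chi=t>1$ has a label invariant under translations of order $t$. Given $m_y=m$ and $\eta_y$, there are $O(q^{n/t-m})$ such labels. So by (6) the sum of $|\omega_\chi(g)|$ over these characters is $O(nq^{1-n/2})$. The weights thus change the result by $O(n^4q^{-n/2})=O(q^{-c})$. ∎

**Proposition 6.2.** *If $n\ge2$ and $g$ has support one in $Sp_{2n}(q)$, or in $\Omega_{2n+1}(q)$ with $q$ odd, then $\nu(g)=1+O(q^{-c})$.*

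*Proof.* For $w$ in the Weyl group $W$, or a torus of type $w$, let $\tau=\pm1$ be the parity of the number of negative cycles. Let $\mathcal T\subset Sp_{2n}(q)$ consist of the identity and the transvections, so that $|\mathcal T|=q^{2n}$.

A flag is fixed by a transvection exactly when its Lagrangian contains the center of the transvection. So the Springer fiber is irreducible of dimension $n^2-n$, and is a union of fibers over the Lagrangian Grassmannian. Its Springer character is therefore linear and restricts to the sign on $S_n$. It is not the sign of $W$, which belongs to the trivial class. Hence it is $\mathrm{sgn}\cdot\tau$, whose fake degree is $q^{n^2-n}$. The description of the Green functions $Q_w$ by the Springer correspondence, valid for all $p$ and $q$ (see [Sho] and [GM, §2.8]), now gives
$$|W|^{-1}\sum_w\mathrm{sgn}(w)\tau(w)Q_w=q^{n^2-n}\,1_{\mathcal T}.$$
Thus $1_{\mathcal T}$ is uniform, and the orthogonality of Green functions yields
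$$\sum_{v\in\mathcal T}\omega_{\mathbf T,s}(v)=q^n\tau(\mathbf T).\tag{7}$$

For a unipotent character $\eta$ of type $B_m$ or $C_m$, let $e(\eta)$ be the $\mu_\eta$-mean of $\tau$. The two types give the same measures on the Weyl group. By (7) for $Sp_{2m}(q)$ we have $e(\eta)=q^{-m}\sum_{v\in\mathcal T}\omega_\eta(v)$. So $|e(\eta)|\le q^m$, and Lemma 3.2(i) gives
$$e_m:=\sum_\eta e(\eta)=q^m(1+O(q^{-c})).$$

For $y=\lambda+\lambda^{-1}\ne\pm2$, let $\kappa(y)=1$ if $\lambda\in\mathbb F_q(y)$ and $\kappa(y)=-1$ otherwise. Put $\kappa(\pm2)=0$. For odd $q$, let $\sigma_\pm(y)$ be the quadratic character of $y\pm2$ in $\mathbb F_q(y)$, so that $\kappa=\sigma_+\sigma_-$. Then $L(\kappa,z)=1-z$, the quotient of the zeta functions of $\mathbb G_m$ and $\mathbb A^1$, and $L(\sigma_\pm,z)=1$. For each of these three choices of $\sigma$, Lemma 3.1(ii) gives
$$\sum_{j=0}^ne_{n-j}K_j=q^n(1+O(q^{-c})).\tag{8}$$

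Let $\theta$ be the torus character dual to $(\mathbf T,s)$. Both $\tau$ and $\theta(-1)$ are products over $y$. For $y\ne\pm2$ the factors are $\kappa(y)^{m_y}$ and, for odd $q$, $\sigma_+(y)^{m_y}$. The latter follows from $y+2=(\lambda^{1/2}+\lambda^{-1/2})^2$.

**Case 1.** $G=Sp_{2n}(q)$. Here $g=\zeta u$ with $\zeta=\pm1$ and $u$ a transvection. All transvections are conjugate under automorphisms, so
$$q^{-n}\bigl(\nu(\zeta)+(q^{2n}-1)\nu(g)\bigr)=\sum_\chi\omega_\chi(\zeta)\,q^{-n}\sum_{v\in\mathcal T}\omega_\chi(v).$$
The sign $\tau$ is constant on the tori of $C_y$ for every $y\ne2$. By (7) and Lemma 2.3, the right side therefore has the form (8), with the factor at $2$ omitted from the Euler product. Here $\sigma=\kappa$ if $\zeta=1$, and $\sigma=\sigma_-$ otherwise. Since $0\le\nu(\zeta)\le k(G)\ll q^n$, the result follows.

**Case 2.** $G=\Omega_{2n+1}(q)$. Put $\iota=(-1)^{(q-1)/2}$. The element $g$ acts as $-1$ on a non-degenerate hyperplane, whose type is $\delta=\iota^n$ because $g\in\Omega$. The indicator function of a semisimple class is uniform [DL, 7.5], and the character formula gives
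$$\omega_{\mathbf T,s}(g)=\theta(-1)\,\frac{\delta+\tau(\mathbf T)}{q^n+\delta}.$$
Here $-1$ denotes the element of the torus with $2n$ eigenvalues $-1$. The factor of $\theta(-1)$ at $y=2$ is $1$, and at $y=-2$ it is $\iota^{m_{-2}}$ times the factor of $\tau$. Hence
$$(q^n+\delta)\,\omega_\chi(g)=\iota^{m_{-2}}\Bigl(\delta\,e(\eta_{-2})\prod_{y\ne\pm2}\sigma_+(y)^{m_y}+e(\eta_2)\prod_{y\ne\pm2}\sigma_-(y)^{m_y}\Bigr).$$
As in (8), each of the two terms sums over $\chi$ to $q^n(1+O(q^{-c}))$. Thus $\sum_\chi\omega_\chi(g)=2+O(q^{-c})$.

If $t_\chi=2$, the divisor is invariant under $y\mapsto-y$. Then $m_2=m_{-2}=m$, say, and $|\omega_\chi(g)|\ll q^{m-n}$. By Lemma 3.1(i) on the line with coordinate $y^2$, there are at most $e^{O(\sqrt n)}q^{n/2-m}$ such labels. Their total contribution is at most $e^{O(\sqrt n)}q^{-n/2}\ll q^{-c}$. Now apply (2). ∎

## 7. Groups of Lie type: conclusion

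**Proof of Theorems 1.1 and 1.2.** By (1), $\nu(g)$ is the average of $\nu_{\tilde G}$ over the lifts of $g$ to any quasisimple cover $\tilde G$. We may ignore finitely many groups. For $SL_2(q)$, the character table gives $\nu=1+O(1/q)$ at all non-central elements (compare [GS, Proposition 5.1]).

Suppose the lifts of $g$ are not minimal. Then Theorem 1.1 follows from Proposition 5.3 for classical groups with $n\ge n_0$. For the remaining groups the rank and the support are bounded, and Proposition 4.2 applies.

Suppose they are minimal. We use the isomorphisms $PSp_4(q)\cong\Omega_5(q)$ and $\Omega_{2n+1}(2^f)\cong Sp_{2n}(2^f)$, and the graph automorphism of $Sp_4(2^f)$. These reduce us to Proposition 6.1 or 6.2, which gives Theorem 1.1.

Finally, a transvection of $PSL_n^\epsilon(q)$ has $d$ lifts to $SL_n^\epsilon(q)$, exactly one of which is a transvection. Averaging the values in Proposition 6.1 gives Theorem 1.2. ∎

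**Proof of Proposition 1.3.** Let $U$ be the unipotent radical of the stabilizer of an $\ell$-space. Let $\chi_0$ be the non-trivial constituent of the permutation character on points. Since all $\rho_\chi(U)\ge0$,
$$|U|^{-1}\sum_{u\in U}\nu(u)\ge1+\rho_{\chi_0}(U)=1+q^{-\ell}+o(1).$$
The identity contributes $k(G)/|U|=o(1)$. The other elements with $\mathrm{rank}(u-1)<\ell$ form a proportion $O(q^{2\ell-n})$ of $U$, and have $\nu(u)\ll n$ by Theorems 1.1 and 1.2. All remaining elements have $\nu(u)=\nu(g_n)$. ∎

**Proof of Corollary 1.5.** Work first over $\overline{\mathbb F}_p$, with split $F$, and let $q\to\infty$ through fields over which $g$ and the components of its fiber are defined. By Propositions 4.2, 6.1 and 6.2 and the reductions above, the fiber has $(m+o(1))q^{\dim\mathbf G}$ rational points. Here $m=n-1$ for transvections in $SL_n$, and $m=1$ otherwise. (For odd $q$, the two lifts of a minimal element to $\mathrm{Spin}_{2n+1}(q)$ are conjugate, so Proposition 6.2 applies to each.)

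By the Lang–Weil estimate, the fiber has dimension $\dim\mathbf G$ and has $m$ components of that dimension. No component can be smaller. The statements on dimensions and components are first-order, so they pass to all algebraically closed fields. A morphism of smooth varieties with all fibers of the expected dimension is flat. ∎

## 8. Alternating groups

**Proof of Theorem 1.4(i).** We use (2) with $H=S_n$. Transposing a partition does not change its character on $A_n$. So we consider $\lambda=(n-k,\mu)$ whose first row is at least as long as its first column. Then $\chi^\lambda(1)\ge e^{ck}$ by [LiSh, §2].

Müller and Schlage-Puchta [MS] proved that, for large $n$, a permutation with at most $f\geq1$ fixed points satisfies $|\omega_\chi(g)|\le\chi(1)^{-\log(n/f)/(32\log n)}$. Hence
$$|\omega_\lambda(g)|\le\exp(-ckn^{-1/20}/\log n).$$
Since $p(k)=e^{O(\sqrt k)}$, the terms with $k\ge k_0=n^{3/20}$ contribute $o(1)$.

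For $k<k_0$, expanding the Jacobi–Trudi determinant along its first row gives
$$\chi^\lambda(g)=\sum_A(-1)^{k-|A|}\,\chi^{\mu/(1^{k-|A|})}(g|_A),$$
where $A$ runs over the $g$-invariant sets of size at most $k$. Each term has absolute value at most $\chi^\mu(1)$. The sets consisting of $k$ fixed points contribute $\binom{\alpha n}k\chi^\mu(1)$.

Put $\delta=k_0/\sqrt n$. A set containing exactly $i<k$ fixed points contains at most $(k-i)/2$ other cycles. So the number of such sets is at most
$$2\,\frac{(\alpha n)^i}{i!}\,n^{(k-i)/2}\le2\,\frac{n^k}{k!}\,\alpha^i\delta^{k-i}.$$
It follows that
$$\chi^\lambda(g)=\chi^\mu(1)\,\frac{n^k}{k!}\Bigl(\alpha^k+O\bigl((\alpha+\delta)^k-\alpha^k\bigr)\Bigr).$$
As $k_0\delta\to0$, the same formula at $g=1$ gives $\chi^\lambda(1)\sim\chi^\mu(1)n^k/k!$.

Let $P(\alpha)=\sum_kp(k)\alpha^k=\prod_i(1-\alpha^i)^{-1}$. Its terms with $k\ge k_0$ also sum to $o(1)$. Therefore
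$$\nu(g)=(1+o(1))P(\alpha)+O\bigl(P(\alpha+\delta)-P(\alpha)\bigr).$$
Finally, $(\log P)'(t)\le(1-t)^{-3}$ and $\delta(1-\alpha)^{-3}\le n^{-1/5}$. So $P(\alpha+\delta)\sim P(\alpha)$. ∎

**Proof of Theorem 1.4(ii).** Choose $k\sim n^{1/20}$ with $m=n-k$ even. Pick a set $K$ of $k$ fixed points of $g$, and a commuting pair $(x_1,y_1)$ in $\mathrm{Sym}(K)$ with $x_1$ odd. As $S_k$ has at least $e^{c\sqrt k}$ odd classes, there are at least $\binom{\alpha n}k\,k!\,e^{c\sqrt k}$ choices.

On the complement of $K$, pick an $m$-cycle $x_2$ such that $x_2g$ is an $m$-cycle. Zagier [Za] showed that every even permutation of $m$ points is a product of two $m$-cycles in at least $2(m-1)!/(m+2)$ ways. For each $x_2$ there are $m$ elements $y_2$ with $x_2^{y_2}=x_2g$. Half of them have the parity of $y_1$, since $x_2$ is odd.

The resulting pairs $(x_1x_2,y_1y_2)$ lie in $A_n\times A_n$ and have commutator $g$. They are distinct because $m>k$. Since $(1-\alpha)k\ll1$, we have $\binom{\alpha n}k\gg\binom nk$. Hence $N(g)\gg n!\,e^{c\sqrt k}/n$, and $\nu(g)\to\infty$. ∎
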